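# Canonical bases for the quantum enveloping algebra of $\mathfrak{gl}(m|n)$ and its simple modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a canonical basis of the negative half of standard quantum $\mathfrak{gl}(m|n)$, for all $m$ and $n$, by globalizing the lattice generated by the Kashiwara operators. It glues together the known bases for $\mathfrak{gl}(m|1)$ and $\mathfrak{gl}(1|n)$, and it descends to every Kac module. For each finite-dimensional simple module, of any atypicality, a rule on lattice paths selects a subset which maps to a basis. For $\mathfrak{gl}(m|1)$ this subset consists of the elements that survive modulo $q$, and we obtain crystal bases on all finite-dimensional simple modules.

**Contents.** 1. Introduction. 2. Standard quantum $\mathfrak{gl}(m|n)$. 3. The lattice $L(\infty)$ and globalization. 4. Simple modules. 5. Examples.

## 1. Introduction

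### 1.1.

The Lusztig–Kashiwara canonical basis of a half quantum group [Ka, Lu] involves no choices, and it supplies a basis in every integrable simple highest weight module. For $\mathfrak{gl}(m|n)$, crystal bases were constructed on polynomial modules by Benkart, Kang and Kashiwara [BKK], and on Kac modules by Kwon [Kw]. When $n=1$, Clark [Cl, Theorem A] proved that the negative half $\mathbf U^-$ for the standard simple system has a crystal basis and a canonical basis. He also proved that the nonzero images of the canonical basis form a basis in each Kac module and each simple polynomial module.

### 1.2.

That theorem has two restrictions, both discussed in [Cl].

The first is the condition $n=1$. The two even factors of $\mathfrak{gl}(m|n)$ carry opposite parameters $q$ and $q^{-1}$. As a result, the bar-invariant bases of [CHW, DG] depend on a choice of PBW basis when $m,n\ge2$. The problem of gluing the canonical bases of the Levi subalgebras is raised in [Cl, §2.2].

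The closest later work is that of Jang, Kwon and Uruno [JKU], who construct a crystal basis of $\mathbf U^-$ for all $m,n$ as a limit of Kwon's crystals. They do not construct a globalization. For $n\ge 2$ their crystal is disconnected, and it is related to Kac modules through an intermediate parabolic Verma module, rather than by the projection from $\mathbf U^-$.

The second restriction excludes the simple modules which are atypical and not polynomial. In these, the nonzero images of the canonical basis can be linearly dependent. The last remark of [Cl] observes, in examples of small rank, that reduction modulo $q$ removes the dependence, and asks for an explanation by crystal bases.

### 1.3.

We remove both restrictions. Let $\mathbb A=\mathbb Z[q,q^{-1}]$, and let $\mathcal A$ be the ring of rational functions regular at $q=0$. Label the odd node $0$ and let $\tilde f_0$ be left multiplication by $F_0$. At *all* even nodes we use Kashiwara's usual lower operators for the parameter $q$. Put
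$$L(\infty)=\sum\mathcal A\,\tilde f_{i_1}\cdots\tilde f_{i_l}1,\qquad B(\infty)=\{\pm\tilde f_{i_1}\cdots\tilde f_{i_l}1+qL(\infty)\}\setminus\{0\}.$$
Each Young diagram $\nu$ in the $m\times n$ rectangle gives an element $F_\nu$, which up to sign is a monomial in the generators (Lemma 2.2). Let $\mathbf M$ be the $\mathbb A$-module generated from the $F_\nu$ by left and right multiplication by even divided powers.

**Theorem A.** *For all $m,n\geq1$, the algebra $\mathbf U^-$ has a basis $\mathcal B$ of bar-invariant weight vectors with the following properties.*

1. *$\mathcal B$ is an $\mathcal A$-basis of $L(\infty)$. For $i\ne0$, the operators $\tilde e_i,\tilde f_i$ preserve $L(\infty)$ and induce mutually inverse partial maps on $B(\infty)$. Reduction modulo $q$ is an isomorphism*
$$\mathbf M\cap L(\infty)\cap\overline{L(\infty)}\longrightarrow\mathbb ZB(\infty),$$
*and its inverse carries $B(\infty)$ onto $\pm\mathcal B$.*
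2. *$\pm\mathcal B$ is stable under reversal of words. For $i\neq0$, each of $F_i^a\mathbf U^-$ and $\mathbf U^-F_i^a$ is spanned by a subset of $\mathcal B$. The basis contains Lusztig's bases for $\mathfrak{gl}(m)$ and $\mathfrak{gl}(n)$ and, up to signs, Clark's bases for $\mathfrak{gl}(m|1)$ and $\mathfrak{gl}(1|n)$.*
3. *If $K(\lambda)$ is a finite-dimensional Kac module with highest weight vector $k_\lambda$, then $\{b\in\mathcal B\mid bk_\lambda\ne0\}$ maps bijectively to a basis of $K(\lambda)$. This basis spans the $\mathcal A$-lattice generated from $k_\lambda$ by the $\tilde f_i$, and the projection from $L(\infty)$ commutes with all $\tilde f_i$ modulo $q$.*

To each $b\in\mathcal B$ with $bk_\lambda\neq0$ we attach two families of non-intersecting lattice paths. Their superposition gives a cup diagram. Let $\mathcal B(\lambda)$ be the set of $b$ for which this is the cup diagram of $\lambda$ (see §4.1 and §4.3).

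**Theorem B.** *Let $V(\lambda)$ be any finite-dimensional simple module with integral highest weight, and let $v_\lambda$ be its highest weight vector. Then $b\mapsto bv_\lambda$ maps $\mathcal B(\lambda)$ bijectively to a bar-invariant basis of $V(\lambda)$.*

We prove the analogous statement for every quotient of a Kac module. The proof also yields a branching rule from $\mathfrak{gl}(m|n)$ to $\mathfrak{gl}(m|n-1)$ and a character formula without signs, both valid for all $V(\lambda)$.

**Theorem C.** *Let $n=1$ and $L(\lambda)=L(\infty)v_\lambda$. For every dominant $\lambda$,*
$$\mathcal B(\lambda)=\{b\in\mathcal B\mid bv_\lambda\notin qL(\lambda)\}.$$
*With signs normalized as in [Cl], the classes of these vectors form a crystal basis of $V(\lambda)$, where $\tilde e_0$ is defined in §4.4.*

### 1.4.

Theorem A rests on a decomposition of $\mathbf U^-$ as a bimodule over its even subalgebra. Each summand is a tensor product of a $\mathfrak{gl}(m)$-bimodule and a $\mathfrak{gl}(n)$-bimodule, so the two parameters can be treated separately. We realize each factor inside an ordinary half quantum group with one extra node. This device is a version of the framing, or thickening, construction of Li [Li], Fang–Lan [FL] and Fang–He [FH].

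Theorem B uses Brundan's decomposition numbers [Br], in the diagrammatic form of Brundan and Stroppel [BS]. The idea of reading a crossingless matching from two families of paths comes from Temperley–Lieb immanants [RS, NP]. Bases indexed by patterns were known for special families, including $\mathfrak{gl}(m|1)$-modules [PT] and polynomial modules [Mo, SV]. Branching rules for polynomial and unitary modules appear in [CPT, GZ].

For $m,n\geq2$, some features of [Cl] are necessarily lost. The operator $\tilde f_0$ has no inverse $\tilde e_0$ on $B(\infty)$. The form $\mathbf M$ is smaller than Lusztig's integral form. The discarded basis elements need not vanish, even in polynomial modules. Section 5 explains why each of these is forced. We do not construct crystal bases on general simple modules when $m,n\ge2$.

### 1.5.

Section 2 fixes notation and collects the known results that we use. Section 3 proves Theorem A, and Section 4 proves Theorems B and C. Section 5 contains the examples.

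## 2. Standard quantum $\mathfrak{gl}(m|n)$

### 2.1. The root data

It is convenient to number everything outwards from the odd node. Let $P$ have the orthogonal basis $\epsilon_1,\dots,\epsilon_m,\delta_1,\dots,\delta_n$, with $(\epsilon_r,\epsilon_r)=1$ and $(\delta_s,\delta_s)=-1$. Put $I=\{1-n,\dots,m-1\}$ and
$$\alpha_r=\epsilon_r-\epsilon_{r+1},\qquad\alpha_0=-\epsilon_1-\delta_1,\qquad\alpha_{-s}=\delta_s-\delta_{s+1}\qquad(r,s>0).$$
This is the standard simple system: our $\epsilon_r$ is the negative of the usual $\epsilon_{m+1-r}$. The coroots are given by $\langle h_i,\lambda\rangle=(\alpha_i,\lambda)$ for $i\ge0$, and $\langle h_i,\lambda\rangle=-(\alpha_i,\lambda)$ for $i<0$.

We write weights as $\lambda=(\lambda^+|\lambda^-)\in\mathbb Z^m\times\mathbb Z^n$, and call $\lambda$ *dominant* if both parts are weakly decreasing. The sum of the entries of an integer vector $\mu$ is denoted $\Sigma\mu$. The weight of a vector $u$ is denoted $|u|$.

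For $k,l\in\mathbb Z^d$, write $k\prec l$ if $k$ is smaller at the last coordinate where they differ. Adding a positive root of $\mathfrak{gl}(d)$ lowers a weight in this total order.

### 2.2. The quantum enveloping algebra

Let $\mathbf U=\mathbf U_q(\mathfrak{gl}(m|n))$ be the $\mathbb Q(q)$-algebra of [Ya], as presented in [Kw, §2.2]. It has generators $E_i,F_i,q^h$, with
$$[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q-q^{-1}},\qquad K_i=q^{h_i}.$$
The defining relations of $\mathbf U^-$ are $F_0^2=0$, commutation of non-adjacent generators, the Serre relations $F_i^2F_j-[2]F_iF_jF_i+F_jF_i^2=0$ for $i\ne0$ and $j=i\pm1$, and
$$F_1F_0F_{-1}F_0+F_0F_{-1}F_0F_1+F_{-1}F_0F_1F_0+F_0F_1F_0F_{-1}=[2]F_0F_1F_{-1}F_0.\tag{2.1}$$
The bar involution fixes the $F_i$ and inverts $q$. The linear anti-involution $\tau$ of $\mathbf U^-$ fixes the $F_i$. Omitting $E_0,F_0$ gives the subalgebra $\mathbf U_{\rm ev}=\mathbf U_q(\mathfrak{gl}(m))\otimes\mathbf U_q(\mathfrak{gl}(n))$.

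For $i\ne0$, the $K_i^{-1}$-component of $[E_i,u]$ defines an operator $e_i$ on $\mathbf U^-$ with
$$e_i(F_j)=\delta_{ij},\qquad e_i(uv)=e_i(u)v+q^{\langle h_i,|u|\rangle}ue_i(v).\tag{2.2}$$
Each $u$ is uniquely a sum $\sum F_i^{(a)}u_a$ with $e_iu_a=0$. The operators $\tilde e_i,\tilde f_i$ replace $F_i^{(a)}$ by $F_i^{(a-1)}$ and $F_i^{(a+1)}$, respectively. On finite-dimensional modules we use the same definition with $E_i$ in place of $e_i$. In both cases $\tilde f_0=F_0$.

For $i\neq0$, the adjoint action of $F_i$ is
$$\operatorname{ad}_i(u)=F_iu-q^{(\alpha_i,|u|)}uF_i.\tag{2.3}$$
It satisfies $\operatorname{ad}_i(uv)=\operatorname{ad}_i(u)v+q^{(\alpha_i,|u|)}u\operatorname{ad}_i(v)$. For the box in row $r$ and column $s$ of the $m\times n$ rectangle, put
$$z_{rs}=\operatorname{ad}_{r-1}\cdots\operatorname{ad}_1\operatorname{ad}_{1-s}\cdots\operatorname{ad}_{-1}(F_0),\qquad |z_{rs}|=\epsilon_r+\delta_s.$$
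By the Serre relations, $\operatorname{ad}_rz_{rs}=z_{r+1,s}$ and $\operatorname{ad}_{-s}z_{rs}=z_{r,s+1}$, and all other $\operatorname{ad}_i$ kill $z_{rs}$. For a set $\chi$ of boxes, let $z_\chi$ be the product of its $z_{rs}$, taken column by column from the left, and downwards in each column.

**Lemma 2.1** ([Kw, §2.4]). *The $z_\chi$ form a basis of the subalgebra $\Lambda$ generated by the $z_{rs}$, and multiplication $\Lambda\otimes\mathbf U^-_{\rm ev}\to\mathbf U^-$ is bijective. Moreover $z_{rs}^2=0$, and $z_{rs}z_{r's'}=-z_{r's'}z_{rs}$ if $r>r'$ and $s<s'$.*

### 2.3. Weight modules

All modules have integral weights, and we ignore parity shifts. Let $W_d(\mu)$ be the simple $\mathbf U_q(\mathfrak{gl}(d))$-module with highest weight vector $w_\mu$, and write $\varpi_k=(1^k,0^{d-k})$. We repeatedly use the following observation.

$(*)$ *A weight-preserving linear map of finite-dimensional $\mathbf U_q(\mathfrak{gl}(d))$-modules which commutes with the $F_i$ is a homomorphism.*

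Indeed, on a weight space where $h_i$ has eigenvalue $a\ge0$, we have $\ker E_i=\ker F_i^{a+1}$. Thus the $F_i$ and the weights determine the $E_i$.

On a tensor product of $\mathbf U_{\rm ev}$-modules we let $F_i$ act by
$$F_i\otimes1+K_i\otimes F_i\quad(i>0),\qquad\qquad F_i\otimes1+K_i^{-1}\otimes F_i\quad(i<0).\tag{2.4}$$
We call these the *standard* and the *conjugate* coproduct. For dominant $\lambda$, the Kac module is
$$K(\lambda)=\mathbf U^-\Big/\sum_{i\ne0}\mathbf U^-F_i^{\langle h_i,\lambda\rangle+1}=\Lambda\otimes W_m(\lambda^+)\otimes W_n(\lambda^-),\tag{2.5}$$
and $V(\lambda)$ is its simple quotient.

Identifying $\Lambda$ with $K(0)$ makes it a $\mathbf U_{\rm ev}$-module on which $F_i$ acts by $\operatorname{ad}_i$. By (2.3) and $(*)$, formula (2.5) expresses $K(\lambda)$ as the tensor product of the $\mathbf U_{\rm ev}$-modules $\Lambda$ and $W_m(\lambda^+)\otimes W_n(\lambda^-)$. Likewise, multiplication in $\Lambda$ is a $\mathbf U_{\rm ev}$-homomorphism.

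Let $\mathcal Y$ be the set of Young diagrams in the $m\times n$ rectangle, and let $\nu^t$ denote the transpose of $\nu$. The dual Cauchy identity gives
$$\Lambda=\bigoplus_{\nu\in\mathcal Y}W_m(\nu)\otimes W_n(\nu^t).\tag{2.6}$$
Set $F_\nu=z_\nu$.

**Lemma 2.2.** *Let $\nu\in\mathcal Y$.*

1. *The $(\nu|\nu^t)$-weight space of $\mathbf U^-$ is spanned by $F_\nu$. For $i\neq0$, $(\nu|\nu^t)+\alpha_i$ is not a weight of $\mathbf U^-$.*
2. *$\overline{F_\nu}=F_\nu$ and $\tau F_\nu=\pm F_\nu$.*
3. *If $\kappa\in\mathcal Y$ is obtained by adding the box $(r,s)$ to $\nu$, then*
$$F_0\,(F_1\cdots F_{r-1})(F_{-1}\cdots F_{1-s})\,F_\nu=\pm F_\kappa.$$

*Proof.* By Lemma 2.1 and (2.6), every weight of $\mathbf U^-$ is obtained from some $(\kappa|\kappa^t)$ by subtracting even simple roots. If $\kappa$ dominates $\nu$ and $\kappa^t$ dominates $\nu^t$, then $\kappa=\nu$. This proves (1).

In the situation of (3), the anticommutation relation gives $F_\kappa=\pm F_\nu z_{rs}$. Expand $z_{rs}$. Every term ending in an even generator contributes zero, by (1) for $\kappa$. Hence
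$$F_\kappa=\pm F_\nu\,(F_{r-1}\cdots F_1)(F_{1-s}\cdots F_{-1})F_0.$$
By induction each $F_\nu$ is a signed monomial, and so is bar-invariant. The involution $\tau$ preserves the line spanned by $F_\nu$, which proves (2). Applying $\tau$ to the last display proves (3). ∎

We normalize (2.6) by $F_\nu=w_\nu\otimes w_{\nu^t}$.

### 2.4. Crystal bases

Let $\tilde{\mathbf f}$ be the negative half of the quantum group of a symmetric generalized Cartan matrix. It is presented by the quantum Serre relations. We use the following facts from [Ka] and [Lu, Chapter 14].

* **(C1)** The $\tilde f_i$ generate from $1$ a crystal basis $(L,B)$. Each $b\in B$ has a unique bar-invariant lift $G(b)\in L$ in the integral form, and these lifts are an $\mathbb A$-basis of that form. They are compatible with passing to a subdiagram.
* **(C2)** This basis is $\tau$-stable. Each of $F_i^a\tilde{\mathbf f}$ and $\tilde{\mathbf f}F_i^a$ is spanned by a subset of it.
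* **(C3)** The projection to an integrable simple highest weight module maps $L$ onto its crystal lattice and commutes with the $\tilde f_i$ modulo $q$. The element $G(b)$ maps to zero exactly when $b$ does. The remaining elements map bijectively to the canonical and crystal bases of the module.
* **(C4)** There is a symmetric form with $(1,1)=1$, $(F_iu,v)=(u,e_iv)$ and $(uF_i,v)=(u,\tau e_i\tau v)$. The canonical basis is *almost orthonormal*: $(G(b),G(b'))\in\delta_{bb'}+q\mathcal A$. The same holds in the modules of (C3), for the form with $(F_iu,v)=(u,q^{-1}K_iE_iv)$ in which the highest weight vector has norm $1$.
* **(C5)** For the standard coproduct, a tensor product of crystal bases is a crystal basis. Its highest weight elements are the $b\otimes b'$ with $b$ of highest weight and $\varepsilon_i(b')\le\langle h_i,|b|\rangle$ for all $i$. Every crystal basis of a finite-dimensional module is isomorphic to a direct sum of those of simple modules.

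We write $(L_d(\mu),B_d(\mu))$ and $(L_d(\infty),B_d(\infty))$ for the crystal bases of $W_d(\mu)$ and $\mathbf U_q^-(\mathfrak{gl}(d))$.

If $\chi$ has $k_s$ boxes in column $s$, put $g(\chi)=\sum_s\binom{k_s}2$. Let $L_\Lambda$ be the $\mathcal A$-span of the $q^{g(\chi)}z_\chi$. The next lemma is a rescaled form of Kwon's crystal on $K(0)$, and its bijection is a version of the dual RSK correspondence.

**Lemma 2.3.** *We have $L_\Lambda=\bigoplus_\nu q^{g(\nu)}L_m(\nu)\otimes L_n(\nu^t)$. There is a bijection $(\nu,a^+,a^-)\leftrightarrow\chi$, where $a^+\in B_m(\nu)$ and $a^-\in B_n(\nu^t)$, such that*
$$q^{g(\nu)}G(a^+)\otimes G(a^-)\equiv\pm q^{g(\chi)}z_\chi\pmod{qL_\Lambda}.$$

*Proof.* The monomials with $k$ boxes, all in a fixed column, form the canonical basis of a copy of $W_m(\varpi_k)$. As a $\mathfrak{gl}(m)$-module, $\Lambda$ is the standard tensor product of its columns, and this action does not change $g(\chi)$.

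Up to sign, $z_\chi$ is also the product taken row by row. As a $\mathfrak{gl}(n)$-module, $\Lambda$ is therefore the conjugate tensor product of its rows. Rescale a product of rows of $\mathfrak{gl}(n)$-weights $\mu_1,\dots,\mu_m$ by $q^{\sum_{r<r'}\mu_r\cdot\mu_{r'}}=q^{g(\chi)}$. This changes $F_i\otimes1+K_i^{-1}\otimes F_i$ into $F_i\otimes K_i+1\otimes F_i$, the standard coproduct with the factors reversed. By (C5), all even Kashiwara operators preserve $L_\Lambda$, and they send the class of each $q^{g(\chi)}z_\chi$ to zero or to such a class up to sign.

It follows that $L'=\bigoplus q^{g(\nu)}L_m(\nu)\otimes L_n(\nu^t)$ lies in $L_\Lambda$. The map $L'/qL'\to L_\Lambda/qL_\Lambda$ commutes with the Kashiwara operators and sends each crystal element to a signed monomial class or to zero.

The image is nonzero, because a sequence of $\tilde e_i$ returns it to the class of $q^{g(\nu)}F_\nu$. If two elements have proportional images, the same sequence takes both to weight $(\nu|\nu^t)$. They then coincide, by Lemma 2.2(1). Counting dimensions and applying Nakayama's lemma finishes the proof. ∎

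## 3. The lattice $L(\infty)$ and globalization

### 3.1. A family of bimodules

Let $\mathbf f=\mathbf U_q^-(\mathfrak{gl}(d))$, let $\nu$ be dominant, and put $\nu(i)=\nu_i-\nu_{i+1}$. Add to the Dynkin diagram a node joined to $i$ by $\nu(i)$ edges. Let $\theta$ be the new generator of the resulting algebra $\tilde{\mathbf f}$, and set
$$T_d(\nu)=\mathbf f\,\theta\,\mathbf f\subset\tilde{\mathbf f},\qquad|\theta|=\nu.$$
This is a sum of weight spaces of $\tilde{\mathbf f}$. It therefore inherits a crystal basis, a canonical basis and the involutions. The operators $e_i$ for the old nodes obey (2.2).

**Proposition 3.1.** *Let $\mathbf f$ act on $W_d(\nu)\otimes\mathbf f$ on the right by multiplication, and on the left by the standard coproduct.*

1. *There is a bimodule isomorphism $\iota:T_d(\nu)\to W_d(\nu)\otimes\mathbf f$ with $\iota(\theta)=w_\nu\otimes1$. Conjugating it by the bar involutions of $T_d(\nu)$, $W_d(\nu)$ and $\mathbf f$ gives an isomorphism $\bar\iota$ for the conjugate coproduct.*
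2. *The map $\iota$ carries the crystal lattice onto $L_d(\nu)\otimes L_d(\infty)$. There is a bijection $b\leftrightarrow(a,x)$ from the crystal of $T_d(\nu)$ to $B_d(\nu)\times B_d(\infty)$ with $\iota G(b)\equiv\pm G(a)\otimes G(x)$ modulo $q$.*
3. *Each of $\iota G(b)$ and $\bar\iota G(b)$ equals $\pm G(a)\otimes G(x)$ plus terms whose first factor has weight $\prec|a|$.*
4. *For dominant $\mu$, we have $G(b)\in\sum_iT_d(\nu)F_i^{\mu(i)+1}$ if and only if $G(x)w_\mu=0$.*

*Proof.* In this proof write $\operatorname{ad}_iu=F_iu-q^{\langle h_i,|u|\rangle}uF_i$.

(1) The Serre relations of degree one in $\theta$ are $\operatorname{ad}_i^{\nu(i)+1}\theta=0$. Hence $T_d(\nu)$ is the free bimodule on $\theta$ modulo these relations.

Let $M$ be the Verma module of highest weight $\nu$. The bimodule map from the free bimodule to $M\otimes\mathbf f$ with $\theta\mapsto w_\nu\otimes1$ satisfies
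$$y\theta y'\longmapsto yw_\nu\otimes y'+(\text{terms with first factor of weight}\prec\nu+|y|),\tag{3.1}$$
so it is bijective. It sends the $i$th relation to $F_i^{\nu(i)+1}w_\nu\otimes1$. These vectors generate the kernel of $M\otimes\mathbf f\to W_d(\nu)\otimes\mathbf f$, which proves (1).

(2) The coproduct preserves integral forms. By (3.1), the vectors $\iota^{-1}(G(a)\otimes G(x))$ are therefore an $\mathbb A$-basis of the integral form of $T_d(\nu)$. We show that they are almost orthonormal.

Let $Z=\iota^{-1}(W_d(\nu)\otimes1)$. It is generated from $\theta$ by the $\operatorname{ad}_i$, which correspond to the $F_i$ on $W_d(\nu)$. The operator $e_i^\tau=\tau e_i\tau$ satisfies
$$e_i^\tau(uv)=q^{\langle h_i,|v|\rangle}e_i^\tau(u)v+ue_i^\tau(v).$$
Its kernel is thus stable under every $\operatorname{ad}_j$, and so contains $Z$. By (C4), for $u,u'\in Z$ and $y,y'\in\mathbf f$,
$$(uy,u'y')=(u,u')(y,y'),\qquad(\operatorname{ad}_iu,u')=(u,e_iu').$$
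From (2.2) we compute
$$e_i\operatorname{ad}_ju=q^{-\langle h_i,\alpha_j\rangle}\operatorname{ad}_je_iu+\delta_{ij}\bigl(1-q^{2\langle h_i,|u|\rangle}\bigr)u.$$
The operator $(1-q^2)q^{-1}K_iE_i$ on $W_d(\nu)$ satisfies the same recursion, so it agrees with $e_i|_Z$. On each weight space, the form on $Z$ is consequently a power of $1-q^2$ times the module form of (C4). This proves almost orthonormality.

Expand a vector of one almost orthonormal $\mathbb A$-basis in terms of another. The lowest-order term of its norm is a sum of squares of integers. Hence the coefficients lie in $\mathbb Z[q]$, and their constant terms form a signed permutation matrix. This proves (2).

(3) By (3.1), the span of the $y\theta y'$ with $\nu+|y|\preceq k$ corresponds to $W_d(\nu)_{\preceq k}\otimes\mathbf f$. This filtration is bar-stable, and bar acts factorwise on its successive quotients.

Consider the component of $\iota G(b)$ whose first factor has the $\prec$-largest weight. Its coefficients are bar-invariant elements of $\mathbb Z[q]$, hence integers. By (2), the component is $\pm G(a)\otimes G(x)$. Applying bar gives the assertion for $\bar\iota$.

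(4) The quotient by the indicated subspace is $W_d(\nu)\otimes W_d(\mu)$. By (2) and (C3), the $G(b)$ with $G(x)w_\mu\neq0$ map to a basis of it. By (C2), so does the set of all $G(b)$ outside the subspace. The two sets must agree. ∎

### 3.2. The canonical basis

**Theorem 3.2.** *There is an isomorphism of $\mathbf U_{\rm ev}^-$-bimodules*
$$\Phi:\bigoplus_{\nu\in\mathcal Y}T_m(\nu)\otimes T_n(\nu^t)\longrightarrow\mathbf U^-,\qquad\theta\otimes\theta\longmapsto F_\nu.$$
*It commutes with bar and with $e_i,\tilde e_i,\tilde f_i$ for $i\ne0$. On each summand it commutes with $\tau$ up to sign.*

*Proof.* By (2.3), left multiplication by an even $F_i$ on $\mathbf U^-=\Lambda\otimes\mathbf U_{\rm ev}^-$ is given by (2.4). By (2.6), this bimodule is
$$\bigoplus_\nu\bigl(W_m(\nu)\otimes\mathbf U_q^-(\mathfrak{gl}(m))\bigr)\otimes\bigl(W_n(\nu^t)\otimes\mathbf U_q^-(\mathfrak{gl}(n))\bigr).$$
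The first bracket carries the standard coproduct and the second carries the conjugate coproduct. Take $\Phi=\bigoplus\iota\otimes\bar\iota$.

By Lemma 2.2, we have $\overline{F_\nu}=F_\nu$, $\tau F_\nu=\pm F_\nu$ and $e_iF_\nu=0$. Together with (2.2), these identities give the remaining assertions. ∎

**Definition 3.3.** The *canonical basis* $\mathcal B$ consists of the elements $\Phi(G(b^+)\otimes G(b^-))$, where $\nu\in\mathcal Y$ and $b^+,b^-$ run through the crystals of $T_m(\nu),T_n(\nu^t)$. If $b^\pm\leftrightarrow(a^\pm,x^\pm)$, we call $(\nu,a^+,a^-,x^+,x^-)$ the *label* of this element.

### 3.3. The odd operator

Let $\kappa$ be a partition with at most $d$ rows, obtained from $\nu$ by adding a box in row $r$. Write $w$ for the highest weight vector of $W_d(\varpi_1)$.

**Lemma 3.4.** *For the standard coproduct, there is a unique homomorphism*
$$p:W_d(\varpi_1)\otimes W_d(\nu)\to W_d(\kappa)\quad\text{with}\quad p(w\otimes F_1\cdots F_{r-1}w_\nu)=w_\kappa.$$
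*It preserves the crystal lattices and induces the projection onto the component $B_d(\kappa)$.*

*Proof.* By Pieri's rule the space of homomorphisms is one-dimensional. By (C5) it contains one with the last property.

The highest weight element of weight $\kappa$ is $w\otimes a$, where $|a|=\nu-\alpha_1-\dots-\alpha_{r-1}$ and $\tilde e_ia=0$ for $i\geq2$. So $a$ is obtained from $w_\nu$ by applying each of $\tilde f_1,\dots,\tilde f_{r-1}$ once. Non-adjacent operators commute, and no $\tilde f_i$ with $i\ge2$ can be moved to the left end. This forces $a=\tilde f_1\cdots\tilde f_{r-1}w_\nu$.

For weight reasons, $\tilde f_1\cdots\tilde f_{r-1}w_\nu=F_1\cdots F_{r-1}w_\nu$. The required normalization thus changes our homomorphism only by a factor in $1+q\mathcal A$. ∎

Let $\varphi_{\kappa\nu}:T_d(\nu)\to T_d(\kappa)$ correspond under $\iota$ to $u\otimes y\mapsto p(w\otimes u)\otimes y$. It preserves crystal lattices, by Proposition 3.1(2). Also
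$$\varphi_{\kappa\nu}(F_1\cdots F_{r-1}\theta)=\theta,\tag{3.2}$$
since the other terms in the expansion (3.1) would give weights of $W_d(\kappa)$ higher than $\kappa$.

**Proposition 3.5.** *For $u^+\in T_m(\nu)$ and $u^-\in T_n(\nu^t)$,*
$$F_0\,\Phi(u^+\otimes u^-)=\sum_\kappa\pm\,\Phi\bigl(\varphi_{\kappa\nu}(u^+)\otimes\varphi_{\kappa^t\nu^t}(u^-)\bigr).$$
*The sum is over the $\kappa\in\mathcal Y$ obtained by adding a box to $\nu$, and the signs depend only on $\kappa$ and $\nu$.*

*Proof.* Left multiplication by $F_0=z_{11}$ affects only the first factor of $\Lambda\otimes\mathbf U^-_{\rm ev}$. The element $z_{11}$ is the highest weight vector of $W_m(\varpi_1)\otimes W_n(\varpi_1)\subset\Lambda$, and multiplication in $\Lambda$ is a $\mathbf U_{\rm ev}$-homomorphism.

By Pieri's rule, the component of $F_0$ from the summand $\nu$ to the summand $\kappa$ vanishes unless $\kappa$ is $\nu$ with a box $(r,s)$ added. In that case it is
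$$c\,\varphi^+\otimes\overline{\varphi^-}$$
for a scalar $c$, where $\varphi^+=\varphi_{\kappa\nu}$ and $\varphi^-=\varphi_{\kappa^t\nu^t}$. The overline denotes conjugation by bar. It appears because the second factor is identified by $\bar\iota$.

Evaluate on $F_1\cdots F_{r-1}\theta\otimes F_{-1}\cdots F_{1-s}\theta$. By (3.2) and Lemma 2.2(3), we get $c=\pm1$.

Multiplication by $F_0$ commutes with bar, so $\varphi^+\otimes\overline{\varphi^-}=\overline{\varphi^+}\otimes\varphi^-$. Hence $\overline{\varphi^-}$ is proportional to $\varphi^-$. By (3.2), they are equal. ∎

### 3.4. Proof of Theorem A

(1) Let $L=\mathcal A\mathcal B$, and let $B$ be the image of $\pm\mathcal B$ in $L/qL$. By Theorem 3.2 and (C1), the even Kashiwara operators preserve $L$ and induce mutually inverse partial maps on $B$.

By Proposition 3.5, $F_0$ preserves $L$. For an element with label $(\nu,a^+,a^-,x^+,x^-)$, at most one summand in that proposition survives modulo $q$, because $w\otimes a^+$ lies in only one crystal component. A surviving summand belongs to $B$. Thus $L(\infty)\subset L$, and every $\tilde f_{i_1}\cdots\tilde f_{i_l}1$ reduces to an element of $B\cup\{0\}$.

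We show by induction on height that every $b\in B$ arises in this way, up to sign. If $\tilde e_ib\neq0$ for some $i\ne0$, apply induction to $\tilde e_ib$.

Otherwise, (C1) shows that each of $b^+,b^-$ is obtained from an element of $\theta$-degree zero by the Kashiwara operator of the extra node. Hence $G(b^\pm)=\theta G(x^\pm)$, and $a^+,a^-$ are highest weight elements.

* If $\nu$ is empty, then $b$ is, up to sign, an element of the crystal of $\mathbf U^-_{\rm ev}$. So $b=\pm1$.
* If $\nu$ is nonempty, remove a corner box. Lemma 3.4 and Proposition 3.5 provide $b'\in B$ in the resulting summand with $\tilde f_0b'=b$.

This completes the induction. Nakayama's lemma gives $L=L(\infty)$, and then $B=B(\infty)$.

Finally, $\mathbf M=\mathbb A\mathcal B$ by (C1). Since $\mathcal B$ is bar-invariant and $\mathbb A\cap\mathcal A\cap\bar{\mathcal A}=\mathbb Z$, we obtain $\mathbf M\cap L\cap\bar L=\mathbb Z\mathcal B$.

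(2) The assertions about $\tau$ and the one-sided ideals follow from Theorem 3.2 and (C2). The summand $\nu=\emptyset$ gives the products of Lusztig's bases.

By (C1), $\mathcal B$ contains the basis constructed for $\mathfrak{gl}(m_1|n_1)$ whenever $m_1\leq m$ and $n_1\leq n$. For $n=1$, our lattice is by definition that of [Cl]. Each element of $\mathcal B$ is then bar-invariant, lies in Lusztig's integral form, and is congruent to a signed element of Clark's crystal. By [Cl, Theorem A], it is a signed element of his canonical basis. The relabeling $i\mapsto-i$ preserves the relations of $\mathbf U^-$ and the Kashiwara operators, and so handles $m=1$.

(3) Write $T_d(\nu;\mu)=T_d(\nu)/\sum_i T_d(\nu)F_i^{\mu(i)+1}$. By (2.5) and Theorem 3.2,
$$K(\lambda)=\bigoplus_\nu T_m(\nu;\lambda^+)\otimes T_n(\nu^t;\lambda^-).$$
Consider the integrable simple module for the enlarged diagram whose highest weight is $\mu(i)$ at each old node and $1$ at the new node. Its part of $\theta$-degree one is $T_d(\nu;\mu)$. By $(*)$, the even Kashiwara operators agree under these identifications.

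Now (C3) gives the basis statement, and compatibility with the even $\tilde f_i$ modulo $qL(\infty)k_\lambda$. Compatibility with $\tilde f_0=F_0$ is immediate. By (1) and Nakayama's lemma, $L(\infty)k_\lambda$ is the lattice generated from $k_\lambda$. ∎

## 4. Simple modules

We fix $m$ and let $n\ge0$ vary. Let $P_n^+$ be the set of dominant weights of $\mathfrak{gl}(m|n)$. For $n=0$, put $K(\lambda)=V(\lambda)=W_m(\lambda^+)$.

### 4.1. Cup diagrams and patterns

For $\lambda\in P_n^+$, call the integers $\lambda_r^+-r$ *red sites*. Call all integers other than the $\lambda^-_s-s$ *blue sites*. Let $d_\lambda(x)\in\{0,1,2\}$ be the number of colors of $x$. A site with exactly one color is labeled $\vee$ if it is red and $\wedge$ if it is blue.

The *cup diagram* $\underline\lambda$ is the unique crossingless diagram of cups and downward rays on the labeled sites in which each cup has $\wedge$ at its left end and $\vee$ at its right end, and each ray ends at a $\wedge$. Write $\omega\subset\lambda$ if $d_\omega=d_\lambda$ and the labels of $\lambda$ orient $\underline\omega$. This means that each cup receives one label of each kind, and each ray receives $\wedge$. If $\omega\subset\lambda$ and $\omega\ne\lambda$, then $\Sigma\omega^+>\Sigma\lambda^+$.

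**Proposition 4.1.** *The multiplicity $[K(\lambda):V(\omega)]$ is $1$ if $\omega\subset\lambda$, and $0$ otherwise.*

*Proof.* For the Lie superalgebra this is Brundan's theorem [Br], in the form of [BS, Theorems 1.1 and 2.1]. Their number line is obtained from ours by $x\mapsto-x-m$. Classical and quantum Kac modules have equal characters, so it suffices to know the same for simple modules.

For $m\neq n$, Geer's theorem [Ge, Theorem 1.2] deforms each simple highest weight $\mathfrak{sl}(m|n)$-module to a quantum highest weight module with the same character. This bounds the weight multiplicities of $V(\lambda)$ above by the classical ones. The classical limit of $V(\lambda)$ is a highest weight module [Kw, §2.6], which gives the opposite bound.

For $m=n$, extend $\lambda$ to a dominant weight of $\mathfrak{gl}(m+1|n)$. In both settings, the simple module for the Levi subalgebra $\mathfrak{gl}(m|n)$ is the sum of those weight spaces of the larger simple module which differ from its highest weight by the Levi root lattice. ∎

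For $\lambda\in P^+_n$ and $\mu\in P_{n-1}^+$, write $\lambda\to\mu$ if
$$\mu_r^+-\lambda_r^+\in\{0,1\}\quad(1\le r\le m),\qquad\lambda_s^-\ge\mu_s^-\ge\lambda^-_{s+1}\quad(1\le s<n).$$
Draw $\lambda$ on a horizontal line and $\mu$ on a line below it. Join their red sites in order by red edges. Join their blue sites in order by blue edges, which are vertical far to the right. Then $\lambda\to\mu$ says exactly that every edge goes from an upper site $x$ to the lower site $x$ or $x+1$.

Erase the edges which carry both colors. At a site with two colors, either no edges or two edges remain. In the latter case join the two edges, and push the junction slightly into the strip. Orient red edges downwards and blue edges upwards. The result is an oriented crossingless tangle whose endpoints are the labeled sites.

The unoriented tangle depends only on $d_\lambda$ and $d_\mu$. Indeed, before erasing, the number of edges from $x$ to $x+1$ is $\sum_{y>x}(d_\mu(y)-d_\lambda(y))$, and all other edges from $x$ are vertical. We denote this tangle by $t(d_\lambda,d_\mu)$. It is defined whenever some pair $\lambda\to\mu$ realizes the two functions.

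Conversely, take any orientation of this tangle which agrees with $\lambda$ along the top. Color its downward edges red and its upward edges blue, and restore the erased edges. This recovers a unique $\mu'$ with $d_{\mu'}=d_\mu$ and $\lambda\to\mu'$.

For $\omega\in P_n^+$ and $\eta\in P^+_{n-1}$, let $D(\omega,\eta)$ be the diagram obtained by placing $t(d_\omega,d_\eta)$ above $\underline\eta$. Set
$$c(\omega,\eta)=\begin{cases}2^\ell&\text{if }D(\omega,\eta)\text{ is defined and consists of }\underline\omega\text{ and }\ell\text{ circles},\\0&\text{otherwise.}\end{cases}$$
Here cups and rays are compared by their upper endpoints.

**Lemma 4.2.** *For $\lambda\in P_n^+$ and $\eta\in P_{n-1}^+$,*
$$\sum_{\mu:\ \lambda\to\mu}[K(\mu):V(\eta)]=\sum_{\omega\subset\lambda}c(\omega,\eta).$$
*At most one term on the right is nonzero.*

*Proof.* Both sides vanish if $D(\lambda,\eta)$ is undefined. Otherwise, by Proposition 4.1 and the preceding discussion, the left side counts the orientations of $D(\lambda,\eta)$ which agree with $\lambda$ along the top and in which all rays point upwards.

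Suppose such an orientation exists. Then no component joins two rays of $\underline\eta$, so deleting the circles leaves a cup diagram oriented by $\lambda$. This is $\underline\omega$ for a unique $\omega\subset\lambda$. Conversely, if deleting the circles leaves $\underline\omega$ with $\omega\subset\lambda$, then such orientations exist. The only freedom is to orient each circle, so their number is $c(\omega,\eta)$. ∎

A *pattern* with top row $\lambda$ is a chain
$$\Gamma=(\lambda=\lambda^n\to\lambda^{n-1}\to\dots\to\lambda^0).$$
Stack its $n$ tangles. All labels on the bottom line are $\wedge$; continue them by rays, and delete all circles. By induction and the proof of Lemma 4.2, the result is $\underline\omega$ for a unique $\omega\subset\lambda$. We call $\omega$ the *type* of $\Gamma$. It satisfies the following recursion.

$(\dagger)$ *If $(\lambda^{n-1}\to\dots\to\lambda^0)$ has type $\eta$, then the type of $\Gamma$ is the unique $\omega\subset\lambda$ with $c(\omega,\eta)\neq0$.*

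We call $\Gamma$ *admissible* if its type is $\lambda$. Equivalently, every strand leaving a $\vee$ on the top line returns to that line to the left of its starting point.

### 4.2. Restriction and initial terms

Put $X=W_m(\lambda^+)$ and $Y=W_n(\lambda^-)$. Grade $K(\lambda)=\Lambda\otimes X\otimes Y$ by giving $z_\chi\otimes X\otimes Y$ the degree $k=(k_1,\dots,k_n)$, where $k_s$ counts the boxes of $\chi$ in column $s$. For $u\ne0$, let $\operatorname{in}(u)$ be its component of $\prec$-largest degree. For a subspace $N$, let $\operatorname{in}(N)$ be the span of the initial terms of its elements. It has the same dimension as $N$.

For $n\geq1$, let $\mathbf U'=\mathbf U_q(\mathfrak{gl}(m|n-1))\subset\mathbf U$. Let $K_{\le j}$ be the sum of the graded pieces with $k_n\le j$.

The weights of $\mathbf U_{\rm ev}^-$ have nonnegative $\delta_n$-coefficient. So $K_{\le j}$ is also the span of the $u(X\otimes Y)$, where $u\in\mathbf U^-$ and $|u|$ has $\delta_n$-coefficient at most $j$. This description shows that $K_{\leq j}$ is a $\mathbf U'$-submodule. Using the grading, we identify the associated graded module with $K(\lambda)$ as a vector space.

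**Lemma 4.3.** *As $\mathbf U'$-modules, $\operatorname{gr}K(\lambda)\cong\bigoplus_{\lambda\to\mu}K(\mu)$.*

*Proof.* Let $Z^s_j\cong W_m(\varpi_j)$ be the span of the monomials with $j$ boxes, all in column $s$. For weight reasons, $\mathfrak{gl}(n-1)$ acts trivially on $Z^n_j$. Hence $M_j=Z_j^n\otimes X\otimes Y$ is a $\mathbf U'_{\rm ev}$-submodule. Pieri's rule and the classical branching rule give
$$M_j\cong\bigoplus W_m(\mu^+)\otimes W_{n-1}(\mu^-),$$
summed over $\lambda\to\mu$ with $\Sigma\mu^+=\Sigma\lambda^++j$. This settles $n=1$.

For $n>1$, note that $E_0$ lowers the total number of boxes, so $E_0M_j\subset K_{\le j-1}$. We obtain a homomorphism from the corresponding sum of Kac modules to $K_{\le j}/K_{\le j-1}$. It is the multiplication map on $\Lambda'\otimes M_j$, where $\Lambda'$ is spanned by the monomials in the first $n-1$ columns. It is bijective by Lemma 2.1. ∎

**Theorem 4.4.** *On restriction to $\mathbf U'$, we have $[V(\lambda):V(\eta)]=c(\lambda,\eta)$ for all $\lambda\in P^+_n$ and $\eta\in P^+_{n-1}$.*

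*Proof.* Fix $\eta$ and put $\Delta(\lambda)=[V(\lambda):V(\eta)]-c(\lambda,\eta)$. Proposition 4.1 and Lemmas 4.2 and 4.3 give
$$\sum_{\omega\subset\lambda}\Delta(\omega)=0.$$
If $\Sigma\lambda^+>\Sigma\eta^+$, the left side in Lemma 4.2 is zero, so both terms of $\Delta(\lambda)$ vanish. The theorem follows by descending induction on $\Sigma\lambda^+$. ∎

Iterating Lemma 4.3 gives a decomposition of vector spaces
$$K(\lambda)=\bigoplus_\Gamma K_\Gamma,$$
indexed by the patterns with top row $\lambda$. Explicitly, put $k_s=\Sigma(\lambda^{s-1})^+-\Sigma(\lambda^s)^+$. Then
$$K_\Gamma=X_\Gamma\otimes Y_\Gamma\subset(Z^1_{k_1}\otimes\dots\otimes Z^n_{k_n}\otimes X)\otimes Y.\tag{4.1}$$
To obtain $X_\Gamma$, take the summand of highest weight $(\lambda^{n-1})^+$ in $Z^n_{k_n}\otimes X$. Tensor it on the left with $Z^{n-1}_{k_{n-1}}$, take the summand of highest weight $(\lambda^{n-2})^+$, and continue. The space $Y_\Gamma$ is the Gelfand–Tsetlin line with rows $(\lambda^s)^-$.

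**Proposition 4.5.** *Let $N$ be a submodule of $K(\lambda)$. Then $\operatorname{in}(N)=\bigoplus K_\Gamma$, summed over the patterns whose type is the highest weight of a composition factor of $N$.*

*Proof.* We use induction on $n$, the case $n=0$ being clear. Let $S$ be the set of $\eta$ such that $c(\omega,\eta)\ne0$ for some composition factor $V(\omega)$ of $N$.

By Theorem 4.4, every composition factor of $\operatorname{gr}N$ has highest weight in $S$. The composition factors of $K(\lambda)$ are distinct, and by Lemma 4.2 each $V(\eta)$ occurs in the restriction of at most one of them. So no composition factor of $\operatorname{gr}K(\lambda)/\operatorname{gr}N$ has highest weight in $S$.

It follows that $\operatorname{gr}N$ is the largest submodule of $\bigoplus K(\mu)$ whose composition factors all have highest weight in $S$. In particular, it is stable under the projections onto the summands. Thus $\operatorname{gr}N=\bigoplus N_\mu$, where $N_\mu\subset K(\mu)$ has exactly those composition factors of $K(\mu)$ which are indexed by $S$.

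The order $\prec$ compares $k_n$ first, so $\operatorname{in}(N)=\bigoplus\operatorname{in}(N_\mu)$. Now apply the induction hypothesis and $(\dagger)$. ∎

### 4.3. Comparison to the canonical basis

Let $b\in\mathcal B$ have label $(\nu,a^+,a^-,x^+,x^-)$, and suppose $bk_\lambda\neq0$. By Proposition 3.1(4), we may regard $x^+$ and $x^-$ as elements of $B_m(\lambda^+)$ and $B_n(\lambda^-)$. Let $\chi$ correspond to $(\nu,a^+,a^-)$ under Lemma 2.3. Then $b\mapsto(\chi,x^+,x^-)$ is a bijection onto the set of all such triples.

Regard the columns $\chi_s$ of $\chi$ as elements of $B_m(\varpi_{k_s})$. Define a pattern $\Gamma(b)$ as follows.

* $(\lambda^s)^+$ is the highest weight of the crystal component containing $\chi_{s+1}\otimes\dots\otimes\chi_n\otimes x^+$.
* $(\lambda^s)^-$ is the highest weight of the $\mathfrak{gl}(s)$-component containing $x^-$.

Put
$$\mathcal B(\lambda)=\{b\in\mathcal B\mid bk_\lambda\neq0\text{ and }\Gamma(b)\text{ is admissible}\}.$$

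**Theorem 4.6.** *Let $N$ be a submodule of $K(\lambda)$. Consider the $b\in\mathcal B$ such that $bk_\lambda\ne0$ and the type of $\Gamma(b)$ is the highest weight of a composition factor of $K(\lambda)/N$. These elements map bijectively to a basis of $K(\lambda)/N$.*

*Proof.* Consider the auxiliary lattice $\mathcal L=L_\Lambda\otimes L_m(\lambda^+)\otimes L_n(\lambda^-)$. The classes $[\chi,x^+,x^-]$ of the vectors $q^{g(\chi)}z_\chi\otimes G(x^+)\otimes G(x^-)$ form a basis of $\mathcal L/q\mathcal L$.

In each degree $k$, the lattice $\mathcal L$ is a power of $q$ times the tensor product of the crystal lattices in (4.1). Every step in the definition of $K_\Gamma$ is a multiplicity-free decomposition. By (C5), we therefore have $\mathcal L=\bigoplus(\mathcal L\cap K_\Gamma)$, and the reduction of $\mathcal L\cap K_\Gamma$ is spanned by the classes with pattern $\Gamma$.

The vector $bk_\lambda$ is the image of $\iota G(b^+)\otimes\bar\iota G(b^-)$ in
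$$(W_m(\nu)\otimes X)\otimes(W_n(\nu^t)\otimes Y).$$
Here the degree $k$ is the weight of the factor $W_n(\nu^t)$. By Proposition 3.1(3), taking the initial term replaces the second bracket by $\pm G(a^-)\otimes G(x^-)$. By Proposition 3.1(2), the first bracket is congruent to $\pm G(a^+)\otimes G(x^+)$. Lemma 2.3 now gives
$$q^{g(\nu)}\operatorname{in}(bk_\lambda)\in\mathcal L,\qquad q^{g(\nu)}\operatorname{in}(bk_\lambda)\equiv\pm[\chi,x^+,x^-]\pmod{q\mathcal L}.\tag{4.2}$$

By Proposition 4.5, the initial terms of the selected vectors are thus a basis of a complement to $\operatorname{in}(N)$. A nontrivial linear combination of the selected vectors has its initial term in this complement, so it cannot lie in $N$. The number of selected vectors is $\dim K(\lambda)-\dim N$, which completes the proof. ∎

Taking $N$ to be the maximal submodule proves Theorem B. This submodule is stable under the bar involution $uk_\lambda\mapsto\bar uk_\lambda$, so bar descends to $V(\lambda)$ and fixes each $bv_\lambda$.

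Reading the weights from (4.1) gives the following formula.

**Corollary 4.7.** *Write $\|\mu\|=\Sigma\mu^--\Sigma\mu^+$. For every $\lambda\in P_n^+$,*
$$\operatorname{ch}V(\lambda)=\sum_{\Gamma\ \mathrm{admissible}}\operatorname{ch}W_m(\lambda^0)\prod_{s=1}^ne^{(\|\lambda^s\|-\|\lambda^{s-1}\|)\delta_s}.$$

### 4.4. Crystal bases for $\mathfrak{gl}(m|1)$

Let $n=1$, and normalize the signs of $\mathcal B$ as in [Cl]. By [Kw] and [Cl, §3.3], the lattice $L^K=L(\infty)k_\lambda$ and the nonzero classes of the $bk_\lambda$ form a crystal basis of $K(\lambda)$. Its odd operators are $F_0$ and an operator $\tilde e_0^K$ induced by the odd quantum differential.

The $K_\Gamma$ are now pairwise non-isomorphic simple $\mathbf U_{\rm ev}$-modules. The projection $\pi:K(\lambda)\to V(\lambda)$ therefore has a unique $\mathbf U_{\rm ev}$-linear section $\sigma$. On $V(\lambda)$ we define
$$\tilde e_0=\pi\,\tilde e_0^K\,\sigma.$$

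*Proof of Theorem C.* The kernel of $\pi$ is a sum of spaces $K_\Gamma$. By Proposition 4.5, these are the ones with $\Gamma$ inadmissible.

For $n=1$, weight vectors are homogeneous, and in each degree $L^K$ differs from $\mathcal L$ by a power of $q$. Hence $L^K=\bigoplus(L^K\cap K_\Gamma)$. By (4.2), the class of a nonzero $bk_\lambda$ lies in the summand indexed by $\Gamma(b)$.

So $\sigma$ identifies $L(\lambda)$ with the sum of the admissible summands of $L^K$. The classes of $bv_\lambda$ for $b\in\mathcal B(\lambda)$ form a basis of $L(\lambda)/qL(\lambda)$, and all other $bv_\lambda$ lie in $qL(\lambda)$.

Every Kashiwara operator on $V(\lambda)$ has the form $\pi\tilde x\sigma$, where $\tilde x$ is the corresponding operator on $K(\lambda)$. It therefore preserves $L(\lambda)$. Modulo $q$, it acts according to the full subgraph on $\mathcal B(\lambda)$ of the crystal graph of $K(\lambda)$. The crystal axioms follow. ∎

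## 5. Examples

### 5.1. Atypical modules for $\mathfrak{gl}(m|1)$

Suppose $\lambda_r^+-r=\lambda^-_1-1$, so there is a single $\vee$. Blue edges to its left are diagonal, and those to its right are vertical. Its strand returns on the left exactly when its own red edge is vertical. Thus $\lambda\to\lambda^0$ is admissible if and only if $\lambda^0_r=\lambda_r^+$.

For instance, take $\lambda=(0,0,-a\,|-a-2)$ with $a\geq0$. The admissible bottom rows are $(0,0,-a)$, $(1,0,-a)$ and $(1,1,-a)$. This gives $\dim V(\lambda)=2a^2+8a+7$, in agreement with [Cl, §5.2].

### 5.2. The canonical basis for $\mathfrak{gl}(2|2)$

We have $F_{(2)}=F_0F_{-1}F_0$ and $F_{(1,1)}=F_0F_1F_0$. In weight $(1,1|1,1)$, the canonical basis is
$$b_1=F_1F_{(2)},\qquad b_2=F_{(2)}F_1,\qquad b_3=F_{-1}F_{(1,1)},\qquad b_4=F_{(1,1)}F_{-1}.$$
By Lemma 2.2(1), these span the intersections of this weight space with the four ideals $F_{\pm1}\mathbf U^-$ and $\mathbf U^-F_{\pm1}$. Any homogeneous basis adapted to these ideals therefore agrees with ours in this weight, up to scalars.

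By (2.1), Lusztig's integral form in this weight is spanned by the $b_j$ and
$$F_0F_1F_{-1}F_0=\frac{b_1+b_2+b_3+b_4}{[2]}.$$
It meets each line $\mathbb Q(q)b_j$ in $\mathbb Ab_j$, but it is larger than $\bigoplus\mathbb Ab_j$. So it has no homogeneous $\mathbb A$-basis adapted to the four ideals. This is why Theorem A uses $\mathbf M$.

Multiplying (2.1) on the left by $F_0$ gives
$$\tilde f_0b_1=-\tilde f_0b_3=\pm F_{(2,1)}.$$
Both $b_1$ and $b_3$ are obtained from $1$ by Kashiwara operators. Hence signs cannot be avoided in $B(\infty)$, and no linear operator $\tilde e_0$ can invert $\tilde f_0$ on it.

### 5.3. A module of atypicality two

Let $\lambda=(0,-1|0,-1)$. The admissible patterns are listed below.

| $\lambda^1$ | possible $\lambda^0$ | contribution to the dimension |
|---|---|---|
| $(0,-1\mid0)$ | $(0,-1),\ (0,0)$ | $3$ |
| $(0,-1\mid-1)$ | $(0,-1),\ (1,-1),\ (0,0),\ (1,0)$ | $8$ |
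| $(0,0\mid-1)$ | $(0,0),\ (1,0)$ | $3$ |

Thus $\dim V(\lambda)=14$, as expected for the deformation of the adjoint module of $\mathfrak{psl}(2|2)$.

By Corollary 4.7, the weight $\lambda+(1,1|1,1)$ has multiplicity one. Since $F_0v_\lambda=0$, relation (2.1) gives
$$b_1v_\lambda=b_3v_\lambda=0,\qquad b_2v_\lambda=-b_4v_\lambda\neq0.$$
Both $b_2$ and $b_4$ survive modulo $qL(\infty)v_\lambda$. So the selection rule of Theorem C does not extend to $\mathfrak{gl}(2|2)$. The rule of Theorem B keeps exactly one of the two.

### 5.4. Polynomial modules for $n\geq2$

For $l\geq1$, the weight $\lambda=(-1,\dots,-1\,|\,l,0,\dots,0)$ is polynomial. It has $\langle h_0,\lambda\rangle=l+1$ and $\langle h_{-1},\lambda\rangle=l$. Applying $E_0$ and $E_{-1}$ shows that
$$[l]\,F_{-1}F_0v_\lambda=[l+1]\,F_0F_{-1}v_\lambda\neq0.$$
As $l$ varies, the annihilator of $v_\lambda$ meets the two-dimensional space $\mathbf U^-_{-\alpha_0-\alpha_{-1}}$ in infinitely many different lines. Consequently, no homogeneous basis of $\mathbf U^-$ has nonzero images forming a basis in every simple polynomial module. This is the mirror image of the dependence found for $\mathfrak{gl}(2|1)$ in [CHW, §8]. For $n\geq2$, a selection rule is therefore needed already for polynomial modules.
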